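\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\W}{\mathbb W}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\al}{\alpha}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\ch}{\operatorname{ch}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\title[Hodge Numbers of Trigonometric KZ Equations]
{Hodge Numbers of Trigonometric KZ Equations and an Affine R-matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
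For real parameters, the solutions of the trigonometric KZ equations carry a Hodge structure. We compute its Hodge numbers for every simple Lie algebra, every $\ka>0$ and generic dynamical parameter. They are the coefficients of commuting difference operators, which are diagonalized by an explicit affine R-matrix. Kostka--Foulkes polynomials are a special case. We deduce a closed formula for the Hodge numbers of the rational KZ equations in all types, and of conformal blocks outside finitely many levels in types $E$ and $F$.
\end{abstract}

\maketitle

\section{Introduction}

Tarasov and Varchenko \cite{TV} used an affine R-matrix, in the sense of Cherednik \cite{Ch}, to describe how the trigonometric KZ equations of a simple Lie algebra $\g$ change under lattice shifts of their parameter $\lambda$. This gave them a gamma function formula for the determinant of a matrix solution. Solutions of KZ equations are periods \cite{SV}, so for real parameters they carry a Hodge structure. A determinant sees only its top exterior power. In this paper we compute all of its Hodge numbers.

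The answer is given by a second affine R-matrix, made of Demazure--Lusztig operators. Multiply these operators over the affine root hyperplanes lying between the fundamental alcove and a point $x$, and apply the product to $e^x$. Call the normalized result $\Psi(x)$. Replacing $e^{\La+\rho}$ by $\Psi(\La+\rho)$ in the Weyl character formula gives a polynomial $\chi_\La$. Our main result is the identity
$$
\sum_y h_V(x,y)\,\Psi(y)\,=\,\chi_{\La_1}\cdots\chi_{\La_n}\,\Psi(x),
\qquad V=V_{\La_1}\otimes\dots\otimes V_{\La_n}.
$$
Here $x$ is generic, and $h_V(x,y)$ is the Hodge polynomial of the trigonometric KZ equations with values in $V[y-x]$ and $\lambda=(x+y)/2$. The $\Psi(y)$ are linearly independent, so the identity determines $h_V$. For large $\ka$ and $x$ near zero, $h_V$ is Lusztig's analog of the weight multiplicity.

It follows that the Hodge polynomials of the rational KZ equations are the structure constants of the basis $\chi_\La$. Belkale, Fakhruddin and Mukhopadhyay \cite{BFM} proved that these polynomials define a ring, and that so do those of conformal blocks. They gave an algorithm for the two rings for $sl_N$ and posed the problem of computing them for general $\g$. They also conjectured that an explicit surjection maps the first ring to the second, and proved this for $sl_2$. Godfard \cite{G} computed the $sl_2$ conformal blocks independently. We compute the first ring for all $\g$ and $\ka>0$. We compute the second ring, with a surjection, at all levels for the classical algebras and $G_2$. For $E_6,E_7,E_8,F_4$ our argument for conformal blocks leaves out finitely many levels. We do not consider the weight filtration, which is studied in \cite{BF2}.

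Several ideas come from other work. The local product structure in Section 2.4 is that of factorizable sheaves \cite{BFS}. Wall crossing for signatures and Hodge filtrations is familiar from unitary representation theory \cite{Y,DV}. Characterizing commuting operators by conditions on hyperplanes is the method of Chalykh and Veselov, cf.\ \cite{ES}. At integer level, products of Demazure--Lusztig operators were used by van Diejen and Emsiz \cite{DE} to diagonalize discrete Laplacians.

Section 2 defines the Hodge polynomials and derives their wall crossing relations. Section 3 constructs the R-matrix and the difference operators. The main theorems are stated and proved in Section 4. Section 5 treats conformal blocks.

\section{Hodge Polynomials}

\subsection{Preliminaries}
Let $\g$ be a complex simple Lie algebra and $\h$ the real span of its roots. We keep the notation $\Sigma,\Sigma_+,\al_i,\omega_i,\rho,Q,Q^+,Q^\vee,P,P^+,P^\vee,\W$ of \cite{TV}. The highest root $\theta$ has $(\theta,\theta)=2$. We write $x\le y$ if $y-x\in Q^+$. Fix a real number $\ka>0$. Put
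$$
\K=\Q(v),\qquad t=v^2,\qquad R=\K[P]^{\W}.
$$

A nonzero $\gamma\in Q^+$ is {\it resonant} for $x\in\h$ if $(x,\gamma)\in\Q+\Q\ka$. The point $x$ is {\it generic} if it has no resonant vectors, and {\it subgeneric} if they span a line. Both properties depend only on the coset $x+P$.

Let $E(x,y)\in\K$ be defined for generic $x$ and $y\in x+P$. Its {\it support} is the set of $\nu$ with $E(x,x+\nu)\not\equiv0$. We call $E$ a {\it step operator} if its support is finite and each $E(x,x+\nu)$ is constant on the chambers of a locally finite family of hyperplanes $(x,\gamma)=c$, where $0\ne\gamma\in Q^+$ and $c\in\Q+\Q\ka$. Subgeneric points are dense in each such hyperplane. For arbitrary $x$ set
$$
E^\pm(x,y)=\lim_{\eps\to+0}E(x\pm\eps\rho,\,y\pm\eps\rho).
$$
Functions of $(x,y)$ are multiplied as matrices indexed by a coset of $P$.

\subsection{The KZ Hodge Structure, \cite{SV,Lo,BBM}}
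Let $n\ge0$, $\La_1,\dots,\La_n\in P^+$, and let $V=V_{\La_1}\otimes\dots\otimes V_{\La_n}$ be the product of the irreducible modules. Fix distinct $z_1,\dots,z_n\in\C^*$. Let $x,y\in\h$ and
$$
\beta:=x+\textstyle\sum_j\La_j-y=\beta_1+\dots+\beta_M,
$$
where the $\beta_a$ are simple roots. If $\beta\notin Q^+$, all polynomials below are zero. The master function is
$$
\Phi=\prod_a u_a^{-(\beta_a,x-\rho)}\prod_{a,j}(u_a-z_j)^{-(\beta_a,\La_j)}\prod_{a<b}(u_a-u_b)^{(\beta_a,\beta_b)}.
$$
Let $U\subset\C^M$ be the complement of all these hyperplanes. The connection $d+\eta$ with $\eta=-\ka^{-1}d\log\Phi$ defines a unitary local system $\cL$ on $U$, to which we give type $(0,0)$. The permutations of variables with equal $\beta_a$ preserve $\eta$. The superscript $\mathrm{sgn}$ denotes the sign component for this group.

Let $Y$ be the normal crossing compactification of $U$ obtained from $(\PP^1)^M$ by blowing up the loci where variables coincide with each other or with one of $0,z_j,\infty$. Let $\eta_E$ be the residue of $\eta$ along a boundary component $E$. Put $\beta_A=\sum_{a\in A}\beta_a$. Along the components where the variables in $A$ go to $0$ or to $\infty$, the residues are
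\begin{equation}\label{res}
\frac{|x|^2-|x-\beta_A|^2}{2\ka}\qquad\text{and}\qquad\frac{|y|^2-|y+\beta_A|^2}{2\ka}.
\end{equation}
The other residues are rational multiples of $1/\ka$ and do not depend on $x$.

For a set $\mathcal E$ of components, extend $\cL$ by zero across those in $\mathcal E$ and by derived direct image across the others. Call the result $\cL_{\mathcal E}$. Define
\begin{align*}
\cH^\circ&=\operatorname{im}\bigl(H^M_c(U,\cL)\to H^M(U,\cL)\bigr)^{\rm sgn},\\
\cH&=\operatorname{im}\bigl(H^M(Y,\cL_{\{\eta_E\ge0\}})\to H^M(Y,\cL_{\{\eta_E>0\}})\bigr)^{\rm sgn}.
\end{align*}
As $z$ varies, $\cH$ is the KZ local system, up to a rank one twist. For generic $x$ it corresponds to the trigonometric equations with values in $V[y-x]$ and $\lambda=(x+y)/2$, see \cite{MV}. For $x,y\in P^++\rho$ it corresponds to the rational equations. From this theory we use only the following fact, proved in \cite{Lo,BBM} and in the appendix of \cite{BFM}. If $\ka$ is rational and $\La_0,\nu\in P^+$, then
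\begin{equation}\label{dim}
\dim\cH=\dim\operatorname{Hom}_\g(V_\nu,V_{\La_0}\otimes V)\qquad\text{for } x=\La_0+\rho,\ y=\nu+\rho .
\end{equation}

The {\it Hodge polynomial} is
$$
h_V(x,y)=\sum_p\dim\Gr_F^p\cH\;t^{\langle\beta\rangle-p},
\qquad
\langle\beta\rangle=\sum_a\Bigl\lceil\frac{(\beta_a,\beta_a)}{2\ka}\Bigr\rceil .
$$
For $\ka\ge1$ we have $\langle\beta\rangle=M$. The polynomial of \cite{BFM} is $t^{\langle\beta\rangle}h_V|_{t\to1/t}$. Define $h^\circ_V$ from $\cH^\circ$ in the same way.

\subsection{Dependence on Parameters}
In the next lemma $\beta$ is fixed when $(\ka,x)$ varies.

\begin{lemma}\label{par}
\begin{enumerate}
\item[I.] The Hodge numbers of $\cH^\circ$ depend only on the integers $\lfloor\eta_E\rfloor$ and $\lceil\eta_E\rceil$. None of them decreases under a small change of $(\ka,x)$.
\item[II.] For small $\eps>0$, $h_V$ at $\ka$ equals $h_V^\circ$ at $\ka+\eps$.
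\item[III.] Let $\ka$ be irrational. Then $h_V=h_V^\circ$ for generic $x$ and for $x\in P$, and \eqref{dim} holds. For generic $x$, $h_V$ is a step operator, invariant under shifts by $\ka P^\vee$, and $h_V(x,x+\nu)|_{t=1}=\dim V[\nu]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Hodge theory of unitary local systems \cite{EV,Ti,Sa} gives
\begin{equation}\label{gr}
\Gr_F^pH^M(Y,\cL_{\mathcal E})=H^{M-p}\bigl(Y,\Omega^p_Y(\log)(\textstyle\sum b_EE)\bigr),
\end{equation}
where $b_E=\lceil\eta_E\rceil-1$ for $E\in\mathcal E$ and $b_E=\lfloor\eta_E\rfloor$ otherwise. The maps between these cohomology groups are strict for $F$, and on $\Gr_F$ they are induced by inclusions of sheaves. So each Hodge number is the rank of a map that depends only on two collections $b_E$. After a small change of parameters, the new pair of sheaves for $\cH^\circ$ lies between the old pair. This proves I.

Increasing $\ka$ moves each nonzero residue towards zero. Hence the collections for $\cH^\circ$ at $\ka+\eps$ are those for $\cH$ at $\ka$. This proves II.

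In III no residue is a nonzero integer, so $\cH=\cH^\circ$. For $x\in P$ the collections $b_E$ are locally constant in $\ka$, which gives \eqref{dim}. A shift by $\ka P^\vee$ multiplies $\Phi^{1/\ka}$ by a symmetric monomial and preserves $\cH^\circ$. Integral weights far inside the dominant chamber are dense modulo $\ka P^\vee$, and for them the right side of \eqref{dim} is $\dim V[y-x]$. Now use I and \eqref{res}.
\end{proof}

\subsection{Factorization}
Here $\ka$ is irrational and $x$ is arbitrary. We use the standard operations on mixed Hodge modules \cite{Sa}, with complex coefficients as in \cite{SS,DV}.

Let $T=(\C^*)^M$, with inclusions $j:T\to\C^M$ and $j':T\to(\PP^1\setminus0)^M$. Let $\cK_!\twoheadrightarrow\cK\hookrightarrow\cK_*$ be the extension by zero, the intermediate extension and the direct image of $\cL[M]$ from $U$ to $T$. They are perverse. For a complex $\mathcal F$ on $\C^M$ put
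$$
[\mathcal F]=\sum_{i,p}(-1)^i\dim\Gr^p_FH^i(\C^M,\mathcal F)^{\rm sgn}\,t^{\langle\beta\rangle-p}.
$$
Set $C_V(x,y)=[Rj_*\cK]$ and $N_V(x,y)=[j_{!*}\cK]$. For $n=0$ we write $C_0,N_0$.

\begin{lemma}\label{fact}
\begin{enumerate}
\item[I.] $C_0(x,y)$ and $N_0(x,y)$ equal $1$ for $y=x$. They vanish unless $y\le x$ and $|x|^2-|y|^2\in2\ka\Z$.
\item[II.] $C_0\,h_V^-=h_V^+\,C_0$ and $N_V=N_0\,h_V^-$.
\item[III.] If $y\in P^+$, then $N_V(x,y)=h_V(x,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with three observations.

(a) Consider the stratum of $(\PP^1)^M$ where the variables in $A$ are $0$, those in $B$ are $\infty$, and the rest lie in $\C^*$. On a Zariski neighborhood of it the arrangement is a product, and $\Phi=\Phi_1\Phi_2\Phi_3\Phi'$. Here $\Phi_1$ and $\Phi_3$ are the master functions with $n=0$ for the pairs $(x,x-\beta_A)$ and $(y+\beta_B,y)$. The factor $\Phi_2$ is the master function for $V$ and $(x-\beta_A,y+\beta_B)$. The form $d\log\Phi'$ is regular and restricts to zero on the stratum. So on this neighborhood each of our extensions is an external product of three extensions, tensored with a unitary rank one local system that is trivial on the stratum.

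(b) For $n=0$, each of our extensions to $\C^M$ is invariant under dilations, up to the rank one local system on $\C^*$ with residue $(|x|^2-|y|^2)/2\ka$. Hence its global cohomology equals its stalk at the origin, and both vanish unless this residue is an integer. This proves I.

(c) On an affine variety, $R\Gamma$ is right exact and $R\Gamma_c$ is left exact for the perverse t-structure. Suppose a right exact and a left exact functor are naturally isomorphic on three perverse sheaves $\mathcal F_1\twoheadrightarrow\mathcal F_2\hookrightarrow\mathcal F_3$. Then their values lie in degree zero, and the middle value is the image of the first in the third.

We claim that
\begin{equation}\label{lim}
[j_!\cK]=h_V^-(x,y).
\end{equation}
By (a), extension at $0$ commutes with extension at $\infty$. So the functors $R\Gamma\circ j_!$ and $R\Gamma_c\circ Rj'_*$ agree on $\cK_!,\cK,\cK_*$. By (c), $R\Gamma(j_!\cK)$ is the image of $R\Gamma(j_!\cK_!)\to R\Gamma(j_!\cK_*)$. These two groups have the form $H^M(Y,\cL_{\mathcal E})$. For both, $\mathcal E$ contains the components at $0$ and none at $\infty$. It contains all remaining components for the first group, and none of them for the second. The shift by $-\eps\rho$ decreases the residues at $0$ and increases those at $\infty$. So the integers $b_E$ in \eqref{gr} are those of $H_c^M(U)$ and $H^M(U)$ at $(x-\eps\rho,y-\eps\rho)$. This proves \eqref{lim}.

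Now stratify $\C^M$ by the set $A$ of vanishing coordinates. The class of $Rj_*\cK$ is the sum of the classes of its restrictions to the strata, extended by zero. By (a) and (b), such a restriction is the tensor product of the complex defining $C_0(x,x-\beta_A)$ with the sheaf $\cK$ for $(x-\beta_A,y)$. The sets $A$ with a given $\beta_A$ form one orbit of the permutation group. By Frobenius reciprocity, the sign component of their total contribution is the product of the two sign components. Thus \eqref{lim} gives $C_V=C_0h_V^-$. The same argument for $j_{!*}\cK$ gives $N_V=N_0h_V^-$.

The substitution $u_a\mapsto1/u_a$ preserves $T$ and changes $(x,y,z)$ to $(-y,-x,1/z)$. It turns $C_V=C_0h^-_V$ into $C_V=h_V^+C_0$. This proves II.

If $y\in P^+$, every residue at $\infty$ is a nonzero rational multiple of $1/\ka$. Consider the three extensions of $\cL[M]$ from $U$ to $\C^M$. By (a) and (b), their direct images on $(\PP^1)^M$ have zero stalks at infinity. So $R\Gamma_c=R\Gamma$ on them, and (c) gives $N_V=h_V^\circ=h_V$.
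\end{proof}

\section{An Affine R-matrix}

\subsection{Operators $G^a$}
An {\it affine root} is a function
$$
a(x)=\frac{2\,((x,\al)-m\ka)}{(\al,\al)},\qquad\al\in\Sigma,\ m\in\Z .
$$
Its reflection is $s_ax=x-a(x)\al$. These reflections generate $\W^a=\W\ltimes\ka Q^\vee$. The hyperplanes $a=0$ cut $\h$ into alcoves, and $o$ denotes the fundamental alcove. A hyperplane $a=0$ is {\it singular} for a coset $X=x+P$ if $a(X)\subset\Z$.

On the space $\K[\h]$ with basis $e^x$, $x\in\h$, define
\begin{equation}\label{G}
G^ae^x=e^x+(1-t)\,\frac{e^{x-\al}-e^{x-\lceil a(x)\rceil\al}}{1-e^{-\al}} .
\end{equation}
Recall the Demazure--Lusztig operators on $\K[P]$,
$$
T_\al=t+\frac{1-te^{-\al}}{1-e^{-\al}}\,(s_\al-1).
$$
They satisfy $(T_\al-t)(T_\al+1)=0$, and the braid relations for the simple roots of any root subsystem \cite{M}.

{\bf Properties of $G^a$.}
\begin{enumerate}
\item[I.] $G^a$ commutes with multiplication by $R$, and $wG^aw^{-1}=G^{a\circ w^{-1}}$ for $w\in\W^a$.
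\item[II.] $G^ae^x$ is supported on the segment $[x,s_ax]$. If $a(x)>0$, then
$$
G^ae^x=e^x+(1-t)\sum_{0<j<a(x)}e^{x-j\al}.
$$
\item[III.] On $\K[P]$, the operator $e^{-x}G^ae^{x}$ equals $T_\al s_\al$ if $-1<a(x)\le0$. It equals $tT_\al^{-1}s_\al=T_\al s_\al+(1-t)s_\al$ if $0<a(x)\le1$.
\item[IV.] $G^aG^{-a}=t$ on each coset for which $a=0$ is not singular.
\item[V.] Let $a_1,\dots,a_k$ be the affine roots that vanish on a face of codimension two and are positive on an adjacent alcove, in angular order. Then $G^{a_1}\cdots G^{a_k}=G^{a_k}\cdots G^{a_1}$.
\end{enumerate}

Properties I--III follow from \eqref{G}, and IV follows from III. To prove V on a coset, note that a small shift of the coset that decreases all $a_j$ changes no ceiling. So we may assume that no $a_j=0$ is singular. Choose $x$ in the coset nearest to a point of the face. Then $0<|a_j(x)|<1$, and the signs $\eps_j$ of $-a_j(x)$ change at most once as $j$ grows. Apply III and cancel a power of $t$ and the longest element of the dihedral group. The identity becomes
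$$
T^{\eps_1}T'^{\,\eps_2}T^{\eps_3}\cdots=T'^{\,\eps_k}T^{\eps_{k-1}}T'^{\,\eps_{k-2}}\cdots,
$$
where $T,T'$ correspond to $a_1,a_k$. Moving the inverse factors to the opposite sides gives the braid relation.

Thus $\{G^a\}$ is a closed affine R-matrix as in \cite{Ch} and \cite[Section 4.2]{TV}. The lattice $P^\vee$ acts by conjugation with $e^{\ka\omega}$.

\subsection{Main Construction}
For alcoves $p,p'$ choose a minimal gallery from $p$ to $p'$. Let $a_1,\dots,a_k$ be the affine roots of the hyperplanes it crosses, in order, taken positive on $p'$. Set
$$
G_{p,p'}=v^{-k}G^{a_1}\cdots G^{a_k}.
$$
By V, this does not depend on the gallery. On a coset $X$ we have
\begin{equation}\label{coc}
G_{p,p'}G_{p',p''}=G_{p,p''}
\end{equation}
provided no singular hyperplane separates $p'$ from both $p$ and $p''$. Indeed, the composite gallery is made minimal by braid moves and by deleting double crossings. The latter occur only at nonsingular hyperplanes, where IV applies.

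For $x\in\h$, let $p'$ be the alcove nearest to $p$ among those whose closure contains $x$. Define
$$
\widehat\Psi_p(x)=G_{p,p'}e^x,\qquad \Psi_p(x)=v^{L(x)}\widehat\Psi_p(x),\qquad
L(x)=\sum_{\al\in\Sigma_+}\Bigl(\Bigl\lceil\frac{(x,\al)}\ka\Bigr\rceil-1\Bigr).
$$
We omit the index $p$ when $p=o$.

\begin{lemma}\label{tri}
Let $c\in p$, and let $\Pi(c)$ be the convex hull of $c+\W(x-c)$ with its vertices removed. Let $k$ be the number of hyperplanes between $p$ and $p'$. Then $\widehat\Psi_p(x)-v^{-k}e^x$ is supported in $\Pi(c)\cap(x+Q)$. In particular, the $\Psi_p(x)$ form a basis of $\K[\h]$.
\end{lemma}

\begin{proof}
Choose the gallery so that it crosses the hyperplanes in the order in which the segment from $c$ to $x$ meets them, at points $c_1,\dots,c_k$. The convex sets $\Pi(c_j)$ are homothetic with center $x$, so $\Pi(c_k)\subset\dots\subset\Pi(c_1)\subset\Pi(c)$. The set $\Pi(c_j)$ is invariant under $s_{a_j}$, and $a_j(x)>0$. By II and descending induction, $G^{a_j}\cdots G^{a_k}e^x-e^x$ is supported in $\Pi(c_j)$. The points of $\Pi(c)$ are nearer to $c$ than $x$ is, which gives the last statement.
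\end{proof}

Let $\Alt=\sum_{w\in\W}(-1)^{l(w)}w$. For $\La\in P^+$ define
\begin{equation}\label{chi}
\chi_\La=\frac{\Alt\Psi(\La+\rho)}{\Alt e^\rho}=\frac{\Alt\bigl(G^{a_1}\cdots G^{a_k}e^{\La+\rho}\bigr)}{\Alt e^\rho}.
\end{equation}
The product is over the pairs $(\al,m)$ with $0<m\ka<(\La+\rho,\al)$, in increasing order of $m/(\La+\rho,\al)$. Ties are broken by perturbing $\La+\rho$. By Lemma \ref{tri} with $c=\eps(\La+\rho)$, the polynomial $\chi_\La$ is $\ch V_\La$ plus a $\Z[t]$-combination of characters with lower highest weights. So the $\chi_\La$ form a basis of $R$, and $\chi_0=1$. A small increase of $\ka$ does not change $\chi_\La$.

\subsection{Difference Operators}
For $f\in R$ and generic $x$ define $D_f(x,y)$ by
$$
f\,\Psi_p(x)=\sum_yD_f(x,y)\,\Psi_p(y).
$$
By I and \eqref{coc}, $D_f$ does not depend on $p$. For $\mu\in P^+$ put $m_\mu=\sum_{\nu\in\W\mu}e^\nu$.

\begin{lemma}\label{D}
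$D_f$ is a step operator. The support of $D_{m_\mu}$ consists of weights $\le\mu$. For $\nu\in\W\mu$ we have $D_{m_\mu}(x,x+\nu)=t^d$, where $d$ is the number of pairs $(\al,m)\in\Sigma_+\times\Z$ with $(x+\nu,\al)<m\ka<(x,\al)$.
\end{lemma}

\begin{proof}
Take $p\ni x$ and apply Lemma \ref{tri} with center $c=x$ to the points $x+\nu$. It shows that the support of $D_{m_\mu}$ lies in $\mu+Q$ and in the convex hull of $\W\mu$. For $\nu\in\W\mu$ the coefficient is $v^{k+L(x)-L(x+\nu)}$, where $k$ hyperplanes separate $x$ from $x+\nu$. This equals $t^d$. For $x$ in a bounded set only finitely many ceilings are involved, so $D_f$ is a step operator.
\end{proof}

Let $\ka$ be irrational and $X$ a subgeneric coset, with primitive resonant vector $\gamma$. There is a unique $b\in\Q$ such that $(x,\gamma)-b\ka$ is rational on $X$. Put
\begin{equation}\label{sigma}
a(x)=\frac{2\,((x,\gamma)-b\ka)}{(\gamma,\gamma)},\qquad\sigma x=x-a(x)\gamma .
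\end{equation}
The only hyperplane that can be singular for $X$ is $a=0$. If $a$ is an affine root and $a(x)\in\Z_{>0}$, set
$$
c(x)=(v^{-1}-v)\,v^{L(x)-L(\sigma x)}.
$$
Otherwise set $c(x)=0$. When $\gamma$ is a simple root, the formula reduces to
\begin{equation}\label{csimple}
c(x)=(1-t)\,t^{\lfloor a(x)(\gamma,\gamma)/2\ka\rfloor}.
\end{equation}

\begin{lemma}\label{wall}
For $x,y\in X$, the operator $E=D_f$ satisfies
\begin{equation}\label{W}
E^+(x,y)+E^+(x,\sigma y)\,c(\sigma y)=E^-(x,y)+c(x)\,E^-(\sigma x,y).
\end{equation}
A term containing a point outside $X$ is taken to be zero.
\end{lemma}

\begin{proof}
Put $\Psi_p^\pm(x)=\lim_{\eps\to+0}e^{\mp\eps\rho}\Psi_p(x\pm\eps\rho)$, and similarly for $\widehat\Psi_p$. The limits are attained, so the $\Psi_p^-(x)$ are linearly independent. It suffices to show, for one $p$, that
$$
\Psi_p^+(x)=\Psi_p^-(x)+c(x)\,\Psi_p^-(\sigma x).
$$
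This is clear if $X$ has no singular hyperplane. Otherwise take $p$ on the side $a<0$.

If $a(x)<0$, no factor jumps. If $a(x)=0$, then $\widehat\Psi_p^+(x)$ has one extra factor, which acts as $v^{-1}$ by II. This is cancelled by the jump of $L$.

If $a(x)>0$, let $x\in p'$, and let the gallery cross $a=0$ from $q$ to $\sigma q$. Only the factor $G^a$ jumps, and by III its jump is $(1-t)\sigma$. By I and \eqref{coc},
$$
\widehat\Psi^+_p(x)-\widehat\Psi^-_p(x)=(v^{-1}-v)\,G_{p,q}\,\sigma\,G_{\sigma q,p'}e^x=(v^{-1}-v)\,\widehat\Psi_p(\sigma x).\qedhere
$$
\end{proof}

\section{Hodge Numbers of KZ Equations}

\subsection{Statement of Results}
Let $\g$ be any simple Lie algebra, $\ka>0$, and $V=V_{\La_1}\otimes\dots\otimes V_{\La_n}$.

\begin{thm}\label{main}
For generic $x\in\h$, the Hodge polynomials of the trigonometric KZ equations are determined by
$$
\sum_y h_V(x,y)\,\Psi(y)=\chi_{\La_1}\cdots\chi_{\La_n}\,\Psi(x).
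$$
In particular, the difference operators $h_V$ commute, and $h_{V\otimes V'}=h_Vh_{V'}$.
\end{thm}

\begin{thm}\label{rat}
For $\La_0\in P^+$, the Hodge polynomials of the rational KZ equations are determined by
$$
\chi_{\La_0}\chi_{\La_1}\cdots\chi_{\La_n}=\sum_{\nu\in P^+}h_V(\La_0+\rho,\nu+\rho)\,\chi_\nu .
$$
\end{thm}

Thus, in our normalization, the enriched representation ring of \cite{BFM} is $\Z[t][P]^\W$ with the basis \eqref{chi}.

{\bf Example.} For $sl_2$ write $\chi_m=\chi_{m\omega_1}$. Then for $m\ge1$,
$$
\chi_1\chi_m=\chi_{m+1}+t^{\lceil(m+1)/\ka\rceil-\lceil m/\ka\rceil}\chi_{m-1},
$$
cf.\ \cite{BFM,G}. For simply laced $\g$ with dual Coxeter number $h^\vee$ and $h^\vee-1\le\ka<h^\vee$, where $h^\vee>2$, we get $\chi_\theta=\ch\g+1-t$.

By Lemma \ref{par}, neither identity changes under a small increase of $\ka$. So in the next two subsections we assume that $\ka$ is irrational.

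\subsection{Proof, I}
We first show that $h_V=D_f$ for some $f\in R$.

Let $X$ be a subgeneric coset, with $\gamma,b,a,\sigma$ as in \eqref{sigma}. We have
$$
|x|^2-|x-k\gamma|^2=2kb\ka+k(\gamma,\gamma)(a(x)-k).
$$
By Lemma \ref{fact}.I, the only possible off-diagonal entry in row $x$ of $C_0$ is $c'(x)=C_0(x,\sigma x)$. It can occur only if $a(x)\in\Z_{>0}$ and $b\,a(x)\in\Z$; otherwise we set $c'(x)=0$. By Lemma \ref{fact}.II, every $h_V$ satisfies \eqref{W} with $c'$ in place of $c$. We shall prove that $c'=c$.

\begin{lemma}\label{fake}
If $c'\ne0$, then $a$ is an affine root.
\end{lemma}

\begin{proof}
Let $c'(x)\ne0$. Take $\nu\in P$ with $(\nu,\gamma)\le0$, and let $V$ be irreducible with extreme weight $\nu$. Apply \eqref{W} to $h_V$ and $y=\sigma x+\nu$. Since $|y-x|>|\nu|$, Lemma \ref{par}.III gives $h_V^\pm(x,y)=0$ and $h_V^-(\sigma x,y)\ne0$. Hence
$$
h_V^+(x,x+s_\gamma\nu)\;c'(x+s_\gamma\nu)\ne0,
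$$
where $s_\gamma$ is the orthogonal reflection. So $s_\gamma\nu$ is a weight of $V$ of the same length as $\nu$, and $s_\gamma\nu\in\W\nu$. These $\nu$ are Zariski dense, so $s_\gamma\in\W$. As $\gamma$ is primitive, it is a root. Now choose $\nu$ with $(\nu,\gamma^\vee)=-1$. Then $a(x+s_\gamma\nu)=a(x)+1$, so $b\,a(x)$ and $b\,(a(x)+1)$ are both integers.
\end{proof}

\begin{lemma}\label{simple}
If $\gamma$ is a simple root, then $c'=c$.
\end{lemma}

\begin{proof}
The definition of $c'$ involves only variables attached to $\gamma$. So $c'$ is the corresponding function for $sl_2$ with parameter $2\ka/(\gamma,\gamma)$. By \eqref{csimple} the same is true of $c$. We may therefore take $\g=sl_2$. By Lemma \ref{fake} we may assume that $a=0$ is a singular hyperplane.

Let $V=V_\omega$ with $\omega=\omega_1$, and put $\xi=(x,\al_1)$. For $y=x-\omega$ we have $Y=\PP^1$ with residues $(\xi-1)/\ka$, $1/\ka$, $-\xi/\ka$. For generic $x$, formula \eqref{gr} shows that $\cH$ is a line with
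$$
p=1+\lfloor(\xi-1)/\ka\rfloor+\lfloor1/\ka\rfloor-\lfloor\xi/\ka\rfloor .
$$
So $h_V(x,x-\omega)=t^{\lfloor\xi/\ka\rfloor-\lfloor(\xi-1)/\ka\rfloor}$. Also $h_V(x,x+\omega)=1$. By Lemma \ref{D}, $h_V=D_{m_\omega}$.

Thus $c$ and $c'$ satisfy \eqref{W} with the same $E$. For $a(x)=1$ and $y=x-\omega$, the relation determines $c(x)$. For $a(x)\ge1$ and $y=\sigma x-\omega$, it determines $c(x+\omega)$ from $c(x)$.
\end{proof}

\begin{lemma}\label{supp}
Let a step operator $E$ satisfy \eqref{W} for all subgeneric cosets with $\gamma$ a simple root. Then its support is $\W$-invariant.
\end{lemma}

\begin{proof}
Let $E(x,x+\nu)\ne0$ on some chamber, and let $\gamma=\al_i$. Since $\ka$ is irrational, the chamber contains subgeneric points for which $a$ is an affine root and $a(x)$ is an arbitrarily large integer. Put $y=\sigma x+s_i\nu$. Then $E^\pm(x,y)=0$, because the support is finite. So \eqref{W} reads
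$$
E^+(x,x+\nu)\,c(x+\nu)=c(x)\,E^-(\sigma x,\sigma x+s_i\nu).
$$
The left side is nonzero, so $s_i\nu$ is in the support.
\end{proof}

\begin{lemma}\label{fV}
We have $c'=c$ for every subgeneric coset. For every $V$ there is $f_V\in R$ with $h_V=D_{f_V}$.
\end{lemma}

\begin{proof}
By Lemmas \ref{wall} and \ref{simple}, Lemma \ref{supp} applies to $h_{V_\mu}-D_{m_\mu}$. Its support does not contain $\mu$. So the coefficients of $h_{V_\mu}$ and $D_{m_\mu}$ agree for all $\nu\in\W\mu$.

By Lemma \ref{fake}, it suffices to compare $c(x)$ and $c'(x)$ when $a$ is an affine root and $a(x)\in\Z_{>0}$. Choose $\nu\in P$ with $(\nu,\gamma^\vee)=-a(x)$, and let $\nu\in\W\mu$. For $y=x+\nu$ we have $a(y)=0$ and $y-\sigma x=s_\gamma\nu$. Relation \eqref{W} becomes
$$
E^+(x,y)-E^-(x,y)=c(x)\,E^-(\sigma x,y).
$$
The three coefficients are nonzero, and they are the same for $D_{m_\mu}$ and $h_{V_\mu}$. Hence $c'(x)=c(x)$.

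Now let $E\ne0$ be any step operator satisfying all relations \eqref{W}, for instance $h_V$. Let $\mu$ be maximal in its support. By Lemma \ref{supp}, $\mu$ is dominant. For $y=x+\mu$, maximality turns \eqref{W} into $E^+(x,y)=E^-(x,y)$. So $E(x,x+\mu)$ has no jumps and is a constant. Subtract this constant times $D_{m_\mu}$. The finite set of dominant weights lying below the support becomes smaller, and we conclude by induction.
\end{proof}

\subsection{Proof, II}
It remains to identify $f_V$. We work on the coset $P$, whose singular hyperplanes are those through the origin.

\begin{lemma}\label{Xi}
For $x\in P^++\rho$ and $w\in\W$ put $B(x,wx)=(-v)^{l(w)}v^{L(x)-L(wx)}$, and let the other entries of $B$ be zero. Let $f\in R$ and $y\in P^+$. Then $(BD_f^-)(x,y)$ is the coefficient of $\chi_{y-\rho}$ in $f\chi_{x-\rho}$ if $y$ is regular, and is zero otherwise.
\end{lemma}

\begin{proof}
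Put $\tau_i=vT_{-\al_i}^{-1}$, and let $\tau_w$ be the product of the $\tau_i$ along a reduced word for $w$. The affine roots occurring in $G_{o,wo}$ are positive at $-\eps\rho$. By property III, $e^{\eps\rho}G_{o,wo}e^{-\eps\rho}=\tau_ww^{-1}$ on $\K[P]$. No singular hyperplane separates $wo$ from $wx$. Hence $\widehat\Psi^-(wx)=\tau_w\widehat\Psi(x)$, and
$$
\Xi(x):=\sum_wB(x,wx)\Psi^-(wx)=\mathbf A\Psi(x),\qquad\mathbf A=\sum_w(-v)^{l(w)}\tau_w .
$$
The operator $\mathbf A$ is $R$-linear. It has the right factor $1-v\tau_i$, which kills $s_i$-invariants. So $\mathbf As_i=-\mathbf A$ for all $i$, and therefore $\mathbf Ag=(\Alt g/\Alt e^\rho)\,\mathbf Ae^\rho$. This gives $\Xi(x)=\chi_{x-\rho}\,\mathbf Ae^\rho$. If $f\chi_{x-\rho}=\sum n_\nu\chi_\nu$, then $f\,\Xi(x)=\sum n_\nu\Xi(\nu+\rho)$. Compare the coefficients of $\Psi^-(y)$.
\end{proof}

\begin{lemma}\label{NB}
$N_0(x,x')=B(x,x')$ for all $x\in P^++\rho$ and $x'\in P$.
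\end{lemma}

\begin{proof}
Let $\Delta(x')=N_0(x,x')-B(x,x')$. By Lemma \ref{fact}.I, $\Delta$ is supported on the points $x'<x$ with $|x'|=|x|$. None of them is dominant. Let $x'$ be maximal in the support. Choose $\mu\in P^+$ with $y=x'+\mu\in P^+$, and put $V=V_\mu$. Since $h_V^-(x'',y)=0$ unless $x''\ge x'$, Lemma \ref{fact} gives
\begin{equation}\label{Delta}
\Delta(x')=h_V(x,y)-(Bh_V^-)(x,y).
\end{equation}

Apply this first to the specialization $v=1$, with $x'$ maximal in its support and $y$ regular. The right side is
$$
\dim\operatorname{Hom}_\g(V_{y-\rho},V_{x-\rho}\otimes V)-\sum_w(-1)^{l(w)}\dim V[y-wx],
$$
which is zero by the Weyl character formula. Hence $\Delta$ vanishes identically at $v=1$.

Now return to $\Delta$ itself. As $x'$ is not dominant, we can choose $\mu$ so that $y$ is dominant and not regular. By Lemmas \ref{fV} and \ref{Xi}, the last term of \eqref{Delta} vanishes. So $\Delta(x')=h_V(x,y)$ has nonnegative coefficients. It vanishes at $v=1$, so it is zero.
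\end{proof}

By Lemmas \ref{fact} and \ref{fV}--\ref{NB},
\begin{equation}\label{last}
f_V\,\chi_{\La_0}=\sum_\nu h_V(\La_0+\rho,\nu+\rho)\,\chi_\nu=\sum_\nu N_V(\La_0+\rho,\nu+\rho)\,\chi_\nu .
\end{equation}
For $\La_0=0$ the form $\eta$ has no pole along $u_a=0$. Translating the variables by $z_1$, we get $N_V(\rho,y)=N_{V'}(\La_1+\rho,y)$, where $V'=V_{\La_2}\otimes\dots\otimes V_{\La_n}$ sits at the points $z_j-z_1$. So \eqref{last} gives $f_V=\chi_{\La_1}f_{V'}$. For $n=0$ the operator $h_V$ is the identity and $f_V=1$. Hence $f_V=\chi_{\La_1}\cdots\chi_{\La_n}$. Theorem \ref{main} now follows from Lemma \ref{fV}, and Theorem \ref{rat} from \eqref{last}. $\square$

\subsection{Application to Weight Multiplicities}
Let $P_\nu$ be the Hall--Littlewood polynomials, and write $\ch V=\sum_{\nu\in P^+}K_{V,\nu}(t)P_\nu$. The $K_{V,\nu}$ are the Kostka--Foulkes polynomials, or Lusztig's analogs of weight multiplicities \cite{Lu}.

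\begin{corollary}
Let $\ka>(\sum_j\La_j+\rho,\theta)$, and let $\eps>0$ be small with $\eps\rho$ generic. Then
$$
h_V(\eps\rho,\nu+\eps\rho)=K_{V,\nu}(t),\qquad\nu\in P^+ .
$$
In particular, the Hodge numbers on $V[0]$ at $\lambda=\eps\rho$ are the multiplicities of Kostant's generalized exponents of $V$.
\end{corollary}

\begin{proof}
Here $\chi_{\La_j}=\ch V_{\La_j}$ and $\Psi(\eps\rho)=e^{\eps\rho}$. Let $\nu$ be a dominant weight of $V$, and let $w$ be minimal in its coset modulo the stabilizer of $\nu$. Then $w\nu+\eps\rho\in wo$. By property III, $\Psi(w\nu+\eps\rho)=t^{-l(w)}e^{\eps\rho}\,T_we^\nu$, where $T_w$ is the product of the $T_{-\al_i}$ along a reduced word. The sum of $T_we^\nu$ over these $w$ is $P_\nu$, see \cite{M}. Apply Theorem \ref{main} with $x=\eps\rho$.
\end{proof}

{\bf Remark.} The derivative of \eqref{W} at $t=1$ gives the jumps of the Hodge type of $\det\cH$. Their positions and sizes match the arguments and exponents of the gamma factors $X_{\al,V[\nu]}$ in \cite[Section 3.4]{TV}.

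\section{Conformal Blocks}

\subsection{Statement of Results}
Fix an integer $\ell\ge1$ and put $K=\ell+h^\vee$. The level of $\La$ is $(\La,\theta)$, and $P_\ell$ is the set of dominant weights of level at most $\ell$. Let $\ka=K/s$ be a Galois twist as in \cite[Definition 1.6]{BFM}. In particular, $s$ is a positive integer prime to $K$ and to all $2/(\al,\al)$.

We use two results of \cite{BFM}, see also \cite{BF2}. Let $\La_0,\dots,\La_n,\nu\in P_\ell$, $x=\La_0+\rho$ and $y=\nu+\rho$.
\begin{enumerate}
\item[I.] $\cH^\circ$ is the Hodge structure of the twisted conformal blocks. Its dimension is the fusion multiplicity, which is given by the Kac--Walton formula.
\item[II.] There is a commutative associative product $*$ on $\K^{P_\ell}$ with unit $[0]$, such that $h_V^\circ(x,y)$ is the coefficient of $[\nu]$ in $[\La_0]*\dots*[\La_n]$.
\end{enumerate}

The singular hyperplanes for the coset $P$ are $(x,\al)\in K\Z$. They are the mirrors of $\W_K=\W\ltimes KQ^\vee$. Let $\mathcal A$ be the fundamental alcove of $\W_K$, with simple reflections $s_0,\dots,s_r$ and length $l$. Define a linear map $\pi:R\to\K^{P_\ell}$ by
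$$
\pi(\chi_{wy-\rho})=(-1)^{l(w)}v^{L(wy)-L(y)-l(w)}\,[y-\rho]
$$
for $y\in P\cap\mathcal A$ and $w\in\W_K$ with $wy$ dominant. Put $\pi(\chi_\La)=0$ if $\La+\rho$ lies on a mirror.

\begin{thm}\label{cb}
Let $\g$ be classical or of type $G_2$, or let $\ell$ exceed a constant depending only on $\g$. Then $\pi$ is a ring homomorphism onto $(\K^{P_\ell},*)$. Thus the Hodge polynomial of conformal blocks is the coefficient of $[\nu]$ in $\pi(\chi_{\La_0}\cdots\chi_{\La_n})$.
\end{thm}

\subsection{Proof}
The next two lemmas hold for all $\g$ and $\ell$.

\begin{lemma}\label{ideal}
The kernel of $\pi$ is an ideal.
\end{lemma}

\begin{proof}
For $w\in\W_K$ put $\cT_w=G_{o,wo}\,w$. This is an $R$-linear operator on $\K[P]$. By \eqref{coc}, $\cT_w\cT_{w'}=\cT_{ww'}$ when the lengths add. Let $p\subset\mathcal A$ be an alcove of $\W^a$ with a wall on the mirror $a=0$ of $s_j$, where $a<0$ on $p$. Then
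\begin{equation}\label{Tj}
\cT_{s_j}=G_{o,p}\,(v^{-1}G^as_j)\,G_{o,p}^{-1}.
\end{equation}
By property III, $G^as_j$ is conjugate to a Demazure--Lusztig operator by a monomial. So $(\cT_{s_j}-v)(\cT_{s_j}+v^{-1})=0$, and the Hecke algebra of $\W_K$ acts on $\K[P]$.

Let $y\in P\cap\overline{\mathcal A}$. All hyperplanes through $y$ are singular. If $s_jy=y$, take for $p$ in \eqref{Tj} the alcove adjacent to $y$; this gives $\cT_{s_j}\widehat\Psi(y)=v\widehat\Psi(y)$. If $w$ is minimal modulo the stabilizer of $y$, then $\widehat\Psi(wy)=\cT_w\widehat\Psi(y)$ by \eqref{coc}. By Lemma \ref{tri}, $\K[P]$ is the direct sum of the Hecke modules generated by the $\widehat\Psi(y)$, and those with $y\in\mathcal A$ are free.

Let $J=\sum_{j\ge0}\operatorname{im}(\cT_{s_j}+v^{-1})$. This is an $R$-submodule. The quotient by $J$ has the basis $\widehat\Psi(y)$, $y\in P\cap\mathcal A$. In it $\widehat\Psi(wy)=(-v)^{-l(w)}\widehat\Psi(y)$, and points on mirrors give zero. For $j\ge1$ we can take $p=o$, so the $j$-th summand of $J$ is the space of $s_j$-invariants. These spaces span the kernel of $g\mapsto\Alt g/\Alt e^\rho$. Hence $\ker\pi$ is the image of $\operatorname{im}(\cT_{s_0}+v^{-1})$ under this $R$-linear map.
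\end{proof}

Thus $\pi$ induces a product on $\K^{P_\ell}$, which we denote by a dot. We must show that it equals $*$.

\begin{lemma}\label{pieri}
Let $\mu,\La\in P_\ell$. Then $[\mu]*[\La]=[\mu]\cdot[\La]$ if $\mu+\La$ has level at most $\ell+1$, and also if $\mu=\theta$.
\end{lemma}

\begin{proof}
By Lemma \ref{par}, $h^\circ\le h$ coefficientwise. So the two are equal whenever the fusion and tensor multiplicities agree. This settles the first case, in which all components have level at most $\ell+1$.

Let $\mu=\theta$ and let $\La$ have level $\ell$. Put $x=\La+\rho$. The only component of level above $\ell+1$ is $\La+\theta$, and $x+\theta=s_0x$. So only the coefficient of $[\La]$ is in question, and its fusion multiplicity is one less than its tensor multiplicity. Let $h$ and $h'$ be the coefficients of $\chi_\La$ in $\chi_\theta\chi_\La$ at $\ka$ and at an irrational $\ka-\eps$. Put $t^e=v^{L(s_0x)-L(x)-1}$. We need $h^\circ=h-t^e$.

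Passing to $\ka-\eps$ does not change the $\chi_\nu$ of level at most $\ell+1$. As in the proof of Lemma \ref{wall}, it adds $(1-t)t^e\chi_\La$ to $\chi_{\La+\theta}$. Hence $h-h'=t^e-t^{e+1}$. The number $\langle\beta\rangle$ is constant near $\ka$. By Lemma \ref{par} and the count of dimensions, $h-h^\circ=t^i$ and $h'-h^\circ=t^j$ for some $i,j$. Therefore $i=e$.
\end{proof}

{\it Classical algebras and $G_2$.} Both rings are generated by the fundamental weights in $P_\ell$, which have level $1$ or $2$. It suffices to compare the operators of multiplication by them. For weights of level $1$ and for $\theta$ they agree by Lemma \ref{pieri}. This finishes types $A$, $C$ and $G_2$.

In types $B$ and $D$, let $\omega\in P_\ell$ have level $2$, and let $Z$ be the kernel of the difference of its two multiplication operators. Then $Z$ contains $P_{\ell-1}$. It is stable under multiplication by $[\theta]$ and by weights of level $1$. We show that $[\La]\in Z$ for $\La$ of level $\ell$, by induction on $(\La,\rho)$.

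If $\La-\mu$ is dominant for $\mu=\theta$ or for some $\mu$ of level $1$, then $[\La]$ is the top term of $[\mu][\La-\mu]$. Otherwise $\La$ is a sum of weights $\omega_k=\epsilon_1+\dots+\epsilon_k$ with $k\ge3$, in the standard coordinates. Take the least such $k$ and put $\La'=\La-\epsilon_k\in P_\ell$. The weight $\La'+\epsilon_1$ has level $\ell+1$, and $\La'+\epsilon_j$ is not dominant for $1<j<k$. So $[\La]$ is the top term of $[\omega_1][\La']$. In both cases $[\La]\in Z$.

{\it Large level.} The algebra $R$ is freely generated by the $\chi_{\omega_i}$. Let $\phi:R\to(\K^{P_\ell},*)$ be the homomorphism with $\phi(\chi_{\omega_i})=[\omega_i]$, and put $S=\ker(\phi-\pi)$. By Lemma \ref{pieri} and induction on $(\La,\rho)$, the space $S$ contains $\chi_\La$ for all $\La\in P_\ell$. By the same lemma, $\chi_\theta S\subset S$.

The product $\chi_\theta\chi_{\La-\theta}$ is $\chi_\La$ plus terms $\chi_\nu$ of smaller level with $|\nu-\La|<3$. By induction on $k$, the space $S$ contains $\chi_\La$ whenever $\La$ has level at most $\ell+k$ and lies at distance at least $3k$ from the walls of the dominant chamber.

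The $R$-module $\K[P]$ is finitely generated. So there is $r_0$, depending only on $\g$, such that the $e^y$ with $y\in P$ in any ball of radius $r_0$ generate it. Let the ball lie in $\mathcal A$, with center in an alcove $p$. By Lemma \ref{tri}, the $\widehat\Psi_p(y)$ with $y$ in the ball span the same space as these $e^y$. The operator $G_{o,p}$ is invertible and $R$-linear, so the $\widehat\Psi(y)=G_{o,p}\widehat\Psi_p(y)$ also generate $\K[P]$. By the proof of Lemma \ref{ideal}, the ideal $\ker\pi$ is then generated by combinations of $\chi_{s_0y-\rho}$ and $\chi_{y-\rho}$ with $y$ in the ball.

For large $\ell$ we can place the ball within distance $1$ of the mirror of $s_0$ and as far as we wish from the other walls. Then these generators lie in $S$, so $\phi(\ker\pi)=0$. Since $\phi$ and $\pi$ agree on the $\chi_\La$ with $\La\in P_\ell$, we get $\phi=\pi$. This proves Theorem \ref{cb}. $\square$

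\end{document}
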